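\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Cb}{\overline{\mathcal{C}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Smooth fit for singular control in arbitrary dimension]{Smooth fit and optimal
reflection for singular stochastic control in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the principle of smooth fit for a convex singular stochastic control problem on an
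infinite horizon in $\R^n$, for every $n$. The value function has locally Lipschitz second
derivatives, the no-action region has a smooth boundary, and the unique optimal control is an
oblique reflection at this boundary. For Brownian motion with Euclidean control cost, Soner and
Shreve established smooth fit in 1989 for $n=2$. Here drift and diffusion are affine and satisfy
a joint monotonicity condition, and the control cost may be anisotropic. The main difficulty is
to bound the second adjoint process from below near the free boundary. We do so by reading it as
a bilinear form along the linearized state equation, and by comparing this form with a
subsolution built from the first adjoint process. The ergodic problem is treated as well.
\end{abstract}

\maketitle

\section{Introduction}

In singular stochastic control the state is displaced by a process of finite variation, at a
price proportional to the displacement. One expects the optimal policy to do nothing while the
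state lies in a certain region, and to reflect the state at the boundary of that region. The
boundary is unknown. The \emph{principle of smooth fit} asserts that the value function is twice
continuously differentiable across it. The principle is used both to locate the boundary and to
justify the description of the optimal policy.

In dimension one the theory goes back to Bene\v s, Shepp and Witsenhausen \cite{BSW} and
Karatzas \cite{Ka}. In higher dimension the dynamic programming equation is an elliptic equation
with a gradient constraint, for which the general regularity theory stops at $C^{1,1}$: see Evans
\cite{Ev}, Wiegner \cite{Wi}, Hynd and Mawi \cite{HM}. Existence and uniqueness of optimal
controls in convex problems were studied by Menaldi and Taksar \cite{MT}. The closest result to
ours is due to Soner and Shreve \cite{SS}. For a \emph{planar} Brownian motion that can be pushed
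in every direction, they proved that the value function and the free boundary are of class
$C^{2,\alpha}$, and they constructed the optimal reflection. For $n\geq3$ the available results
comprise: control along one fixed direction, Soner and Shreve \cite{SS2}; radially symmetric
data, Kruk \cite{Kr2} and Hynd \cite{Hy}; characterizations of the optimal control through
generalized Skorokhod problems, which bypass the regularity of the boundary, Kruk \cite{Kr1} and
Dianetti and Ferrari \cite{DF}. To our knowledge, smooth fit for the problem of \cite{SS} has
remained open in every dimension $n\geq3$.
\bigskip

The aim of this paper is to settle this question. We consider the state equation
\begin{equation}\label{eq:state}
X_t=x+\int_0^t b(X_\theta)\,d\theta+\int_0^t\sigma(X_\theta)\,dW_\theta-\xi_t ,
\end{equation}
with affine $b$ and $\sigma$, and we minimize
\begin{equation}\label{eq:cost}
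J(x,\xi)=\E\int_0^\infty e^{-rt}f(X_t)\,dt+\E\int_{[0,\infty)}e^{-rt}\ell(d\xi_t).
\end{equation}
Here $f$ is uniformly convex, and $\ell$ is the support function of a smooth convex body
$K=\{H\leq0\}$. If $L$ is the generator of the uncontrolled state, the equation for the value
function $V$ is
\begin{equation}\label{eq:HJB}
\max\big\{rV-LV-f,\ H(\nabla V)\big\}=0 ,
\end{equation}
and the no-action region is $\C=\{H(\nabla V)<0\}$.
\smallskip

Our approach comes from the stochastic maximum principle. Up to sign, $\nabla V$ and $D^2V$,
evaluated along the state, are the first and the second adjoint process. The equation for the
second one is of little use here: its martingale term involves third derivatives of $V$, and its
boundary values are exactly what we have to find. Orrieri and Veverka \cite{OV}, following
Fuhrman, Hu and Tessitore \cite{FHT}, deal with a second adjoint equation that cannot be
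estimated by giving it up. They describe the second adjoint as a bilinear form in the solution
$y$ of the linearized state equation, and they control $y$ by a joint monotonicity condition on
drift and diffusion. We use this idea twice. On the whole time axis it bounds $D^2V$ from above.
Stopped at the exit time $\tau$ from $\C$, it gives
\begin{equation}\label{eq:introdual}
\ip{D^2V(x)\eta}{\eta}\geq\E\int_0^\tau e^{-rt}\ip{D^2f(X_t)y_t}{y_t}\,dt,\qquad y_0=\eta ,
\end{equation}
and this requires no information on $\partial\C$.
\smallskip

To exploit \eqref{eq:introdual} one has to know that the exit time is not too short, and this
would fail near a sharp corner of $\C$. The new ingredient of the paper removes this obstacle.
We show that the function $s=\sqrt{-H(\nabla V)}$, which measures the distance of the first
adjoint from $\partial K$, satisfies
\[
Ls\geq-M\qquad\text{in }\C
\]
for some constant $M$. Together with \eqref{eq:introdual}, this yields $D^2V\geq\kappa sI$ with
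$\kappa>0$. It follows that $\partial\C$ is a Lipschitz hypersurface, transversal to the
direction of the push. From there the regularity can be raised step by step.

The main result, Theorem \ref{thm:main}, states that in every dimension
\[
V\in C^{2,1}_{\rm loc}(\R^n),\qquad \partial\C\in C^\infty ,
\]
and that the optimal control, after a possible initial jump, reflects the state at $\partial\C$
in the direction $-DH(\nabla V)$. The regularity of $V$ is optimal, since $V$ is never of class
$C^3$. Theorem \ref{thm:erg} is the counterpart for the ergodic problem of \cite{Hy}, without
any symmetry assumption.
\smallskip

Several steps are borrowed. The penalization, the obstacle problem for $-H(\nabla V)$ and the
final appeal to free boundary theory follow the plan of \cite{SS}. The bound on $Ls$ is in the
spirit of the Aronson--B\'enilan estimate \cite{AB} and of pointwise inequalities for biharmonic
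equations \cite{NNP}. Gaining a derivative by integration along a transversal field is a device
from the theory of oblique derivative problems \cite{Li}. From \cite{OV} we take the method
described above, but no theorem.

Sections \ref{sec:ass} and \ref{sec:ex} present the hypotheses and some examples. In Section
\ref{sec:state} we construct a convex solution of \eqref{eq:HJB}. Sections \ref{sec:first} and
\ref{sec:second} contain the estimates on the first and on the second adjoint. The free boundary
is studied in Section \ref{sec:fb}. The main theorem is stated and proved in Section
\ref{sec:main}, and two proofs are deferred to the Appendix.

\section{Assumptions and preliminaries}\label{sec:ass}

Let $W=(W^1,\dots,W^d)$ be a Brownian motion on $(\Omega,\mathcal F,\mP)$, with its completed
natural filtration. An admissible control is an adapted c\`adl\`ag process $\xi$ with values in
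$\R^n$, locally of finite variation, with $\xi_{0-}=0$. If $d\xi=\gamma\,d|\xi|$ is its polar
decomposition, then $\ell(d\xi)$ stands for $\ell(\gamma)\,d|\xi|$. We set
$V(x)=\inf_\xi J(x,\xi)$ and
\[
a=\tfrac12\sigma\sigma^T,\qquad Lv=\Tr(aD^2v)+b\cdot\nabla v,\qquad
\Gamma(v,w)=\ip{a\nabla v}{\nabla w},\qquad\Gamma(v)=\Gamma(v,v).
\]
Note that $Lv=\dv(a\nabla v)+\tilde b\cdot\nabla v$ for a smooth vector field $\tilde b$.
\bigskip

\noindent\textbf{Hypotheses.} There are constants $0<c_0\leq C_0$ and $c\in\R$ for which the
following conditions hold.

\begin{itemize}
\item[(H1)] (\textbf{Dynamics}) The drift and the columns of $\sigma$ are affine:
$b(x)=Bx+b_0$ and $\sigma^j(x)=\Sigma_jx+\sigma_0^j$. The matrix $a(x)$ is positive definite for
every $x$.\smallskip

\item[(H2)] (\textbf{Running cost}) $f\in C^\infty(\R^n)$ and $c_0I\leq D^2f\leq C_0I$.\smallskip

\item[(H3)] (\textbf{Cost of the control}) $\ell(\gamma)=\max_{p\in K}p\cdot\gamma$, where
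$K=\{H\leq0\}$, $H\in C^\infty(\R^n)$, $D^2H\geq c_0I$ and $H(0)<0$.\smallskip

\item[(H4)] (\textbf{Joint monotonicity}) $r>2\max\{c,0\}$ and
\[
\ip{By}{y}+\frac12\sum_{j=1}^d|\Sigma_jy|^2\leq c|y|^2,\qquad y\in\R^n .
\]
\end{itemize}

\begin{remark}
\begin{itemize}
\item[]
\item[(a)] The inequality in (H4) is the joint monotonicity condition of \cite{OV} with
parameter $1/2$. If $b$ and $\sigma$ are constant, every $r>0$ is allowed.
\item[(b)] By convexity of $H$,
\begin{equation}\label{eq:nup}
DH(p)\cdot p\geq H(p)-H(0).
\end{equation}
If $p\in\partial K$, then $p$ is the only maximizer of $q\mapsto q\cdot DH(p)$ over $K$. In
particular $\ell(DH(p))=p\cdot DH(p)$.
\item[(c)] We take $f$ smooth, whereas \cite{SS} needs only $f\in C^{2,1}_{\rm loc}$. We do not
treat nonlinear or degenerate dynamics.
\end{itemize}
\end{remark}

We shall study a solution of \eqref{eq:HJB} first, and identify it with $V$ only at the end. The
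following class is convenient. It allows $r=0$, in view of the ergodic problem.

\begin{definition}\label{def}
Let $r\geq0$. A function $u:\R^n\to\R$ is a \emph{convex solution} if:
\begin{itemize}
\item[(i)] $u$ is convex and bounded from below, and $\nabla u$ is Lipschitz;
\item[(ii)] $z:=-H(\nabla u)\geq0$, and $ru-Lu\leq f$ a.e., with equality in $\C:=\{z>0\}$;
\item[(iii)] on every ball, $Lz$ is bounded from above in the sense of distributions.
\end{itemize}
\end{definition}

\section{Motivations and examples}\label{sec:ex}

Let us explain why the plane is special. Take $H(p)=|p|^2-1$ and $L=\Delta$. In $\C$ the equation
determines the trace of $D^2V$, and $\nabla z=-2D^2V\,\nabla V$ determines $D^2V$ on one vector.
A symmetric $2\times2$ matrix can be recovered from these data. Thus, for $n=2$, continuity of
$\nabla z$ already gives continuity of $D^2V$ up to $\partial\C$. For $n\geq3$, the trace-free
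part of $D^2V$ on the hyperplane orthogonal to $\nabla V$ is left undetermined.
\smallskip

The following models satisfy our hypotheses.

\begin{enumerate}
\item \textbf{The problem of Soner and Shreve.} Take $b=0$, $\sigma=\sqrt2\,I$ and
$\ell(\gamma)=|\gamma|$. Then \eqref{eq:HJB} reads
$\max\{rV-\Delta V-f,\ |\nabla V|^2-1\}=0$.\smallskip

\item \textbf{Correction of a linear system.} Take $b(x)=Bx+b_0$ and a constant invertible
$\sigma$. The price of a displacement may be any $\ell$ as in (H3), for instance
$\ell(\gamma)=|A\gamma|+e\cdot A\gamma$ with $A$ invertible and $|e|<1$.\smallskip

\item \textbf{Multiplicative noise.} Take $dX=-kX\,dt+\varsigma X\,dW^0+dW-d\xi$, where $W^0$ is
a scalar Brownian motion independent of the $n$-dimensional Brownian motion $W$. Then
$c=\varsigma^2/2-k$, and every discount is allowed if $\varsigma^2\leq2k$.
\end{enumerate}

Some regularity of $K$ is necessary. If $\ell(\gamma)=\sum_i|\gamma_i|$, $f(x)=|x|^2$ and
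$L=\Delta$, the problem splits into $n$ scalar problems, and the no-action region is a cube.

\section{State equation and penalized problem}\label{sec:state}

Since the coefficients are affine, \eqref{eq:state} has a unique solution, which is an affine
function of $(x,\xi)$. The states that start from $x+\eta$ and from $x$ under the same control
differ by the solution of the linearized equation
\begin{equation}\label{eq:lin}
dy_t=By_t\,dt+\sum_{j=1}^d\Sigma_jy_t\,dW^j_t,\qquad y_0=\eta .
\end{equation}
By It\^o's formula and (H4),
\begin{equation}\label{eq:ybound}
\E|y_t|^2\leq e^{2ct}|\eta|^2 .
\end{equation}
For $x,p\in\R^n$ and a symmetric matrix $P$ we define
\begin{equation}\label{eq:Psi}
\Psi(x,p,P)=\sum_{i=1}^n\partial_iH(p)\Big(\partial_if-rp_i+\Tr(\partial_ia\,P)
+\partial_ib\cdot p\Big)-\Tr\big(aP\,D^2H(p)\,P\big).
\end{equation}
Suppose that $v$ is smooth and $Lv=rv-f+h$ in an open set. Differentiating this equation and
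using the chain rule, we find
\begin{equation}\label{eq:Lz}
L\big(-H(\nabla v)\big)=\Psi(x,\nabla v,D^2v)-DH(\nabla v)\cdot\nabla h .
\end{equation}

\begin{theorem}\label{thm:exist}
Under (H1)--(H4) there exists a convex solution.
\end{theorem}

\begin{proof}
Adding a constant to $f$, we may assume that $f\geq0$. Let $\beta\geq0$ be a smooth convex
function on $\R$ that vanishes exactly on $(-\infty,0]$, and put $\Phi_m=m\,\beta\circ H$. This
function is convex and superlinear, and $\min\Phi_m=\Phi_m(0)=0$. Its Legendre transform
$\Phi_m^*$ is therefore finite, convex and nonnegative, with $\Phi_m^*(0)=0$. Let
\[
u_{m,N}(x)=\inf_{|v|\leq N}\E\int_0^\infty e^{-rt}\big(f(X_t)+\Phi_m^*(v_t)\big)\,dt ,
\]
where $v$ is progressive and $X$ solves \eqref{eq:state} with $d\xi=v\,dt$.

The functional is jointly convex in $(x,v)$, so $u_{m,N}$ is convex. The choice $v=0$ and (H4)
give $0\leq u_{m,N}\leq C(1+|x|^2)$, and hence $|\nabla u_{m,N}|\leq C(1+|x|)$, with $C$
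independent of $m$ and $N$. Using one control for the three initial points $x$ and $x\pm\eta$, we
obtain from \eqref{eq:ybound}
\[
u_{m,N}(x+\eta)+u_{m,N}(x-\eta)-2u_{m,N}(x)\leq C_0\,\E\int_0^\infty e^{-rt}|y_t|^2dt
\leq\frac{C_0}{r-2c}|\eta|^2 .
\]
Thus $0\leq D^2u_{m,N}\leq C_0(r-2c)^{-1}I$.

By dynamic programming (see \cite[Chapter 4]{Ph}), $u_{m,N}$ is a viscosity solution, and hence
an a.e.\ solution, of
\[
ru-Lu+\max_{|v|\leq N}\big\{v\cdot\nabla u-\Phi^*_m(v)\big\}=f .
\]
The maximum equals $\Phi_m(\nabla u)$ wherever $|D\Phi_m(\nabla u)|\leq N$. By the gradient
bound, we can choose $N=N(m)$ so that $u_m:=u_{m,N(m)}$ solves
\begin{equation}\label{eq:pen}
ru_m-Lu_m+m\beta\big(H(\nabla u_m)\big)=f\qquad\text{in }\{|x|<m\}.
\end{equation}
By elliptic regularity, $u_m$ is smooth in this ball.

A subsequence of $(u_m)$ converges in $C^1_{\rm loc}$ to a function $u$ that satisfies (i). By
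\eqref{eq:pen}, the functions $m\beta(H(\nabla u_m))$ are nonnegative and locally uniformly
bounded. Hence $H(\nabla u)\leq0$ and $ru-Lu\leq f$. On a compact subset of $\C$ the penalty
vanishes for large $m$, so (ii) holds. Finally, let $z_m=-H(\nabla u_m)$ and
$\nu_m=DH(\nabla u_m)$. By \eqref{eq:Lz} and the convexity of $u_m$,
\[
Lz_m=\Psi(x,\nabla u_m,D^2u_m)-m\beta'(-z_m)\ip{D^2u_m\,\nu_m}{\nu_m}
\leq\Psi(x,\nabla u_m,D^2u_m).
\]
The right-hand side is locally bounded, uniformly in $m$. This gives (iii).
\end{proof}

\section{First adjoint}\label{sec:first}

In this section and in the next two, we assume (H1)--(H3) and fix a convex solution $u$, with
$r\geq0$. We write
\[
p=\nabla u,\qquad P=D^2u,\qquad\nu=DH(p),\qquad z=-H(p),\qquad s=\sqrt z .
\]
The functions $p$, $P$ and $\nu$ are bounded, $\nu$ is Lipschitz, and $\nabla z=-P\nu$. The
letter $C$ denotes constants that may depend on the data and on $u$.

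\begin{lemma}\label{lem:z}
The set $\C$ is nonempty and bounded, and $u$ is smooth in $\C$. Moreover,
$z\in W^{2,q}(\R^n)$ for every $q<\infty$, and
\begin{equation}\label{eq:obst}
Lz=\Psi(x,p,P)\,\chi_\C\quad\text{a.e.},\qquad|\nabla z|^2\leq Cz .
\end{equation}
In particular, $s$ is Lipschitz on $\R^n$.
\end{lemma}

\begin{proof}
Since $u$ is bounded from below, $\inf|p|=0$, and so $\C\neq\emptyset$. In $\C$ the function $u$
solves $ru-Lu=f$, and hence it is smooth there. By convexity, and because $p\in K$, we have
$f\leq ru-b\cdot p\leq C(1+|x|)$ in $\C$. By (H2), $\C$ is bounded.

By \eqref{eq:Lz}, $Lz=\Psi(x,p,P)$ in $\C$, and this function is bounded. Let $\varphi$ be a
smooth convex function with $0\leq\varphi'\leq1$ that vanishes near $0$. Then $\varphi(z)$ is
smooth on $\R^n$, and $L\varphi(z)=\varphi'(z)Lz+\varphi''(z)\Gamma(z)\geq-C$. Letting $\varphi$
tend to the identity on $[0,\infty)$, we get $Lz\geq-C$ in the sense of distributions. Together
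with (iii), this shows that $Lz\in L^\infty$. Hence $z\in W^{2,q}$ for all $q<\infty$. The first
and second derivatives of $z$ vanish a.e.\ on $\{z=0\}$, which proves the identity in
\eqref{eq:obst}.

Let $x\in\C$ and $0<\rho\leq1$. Since $z\geq0$ and $|Lz|\leq C$, Harnack's inequality gives
$z\leq C(z(x)+\rho^2)$ on $B_\rho(x)$. The interior gradient estimate then gives
$|\nabla z(x)|\leq C(z(x)/\rho+\rho)$; see \cite[Theorems 9.11, 9.20 and 9.22]{GT}. We conclude
by choosing $\rho=\min\{1,\sqrt{z(x)}\}$.
\end{proof}

We have no bound on $\nabla P$ near $\partial\C$. It enters the next computation with a good
sign, thanks to the uniform convexity of $H$.

\begin{lemma}\label{lem:bih}
We have $L(Lz)\leq C$ in $\C$.
\end{lemma}

\begin{proof}
Differentiating $Lu=ru-f$ once and twice, we get $|Lp|\leq C$ and $|LP|\leq C(1+|\nabla P|)$ in
$\C$. We apply $L$ to $\Psi(x,p,P)$, whose arguments range in a bounded set. By the chain rule,
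all terms are $O(1+|\nabla P|)$, except the one with two derivatives of $\Psi$ in $P$. Put
$Q^j=(\sigma^j\cdot\nabla)P$. By \eqref{eq:Psi}, that term equals
\[
-\sum_{j=1}^d\Tr\big(aQ^j\,D^2H(p)\,Q^j\big)\leq-C^{-1}|\nabla P|^2 ,
\]
because $a$ is uniformly positive on $\Cb$ and $D^2H\geq c_0I$. Therefore
\[
L(Lz)\leq-C^{-1}|\nabla P|^2+C(1+|\nabla P|),
\]
and the right-hand side is bounded from above.
\end{proof}

The following estimate is the heart of the paper.

\begin{proposition}\label{prop:AB}
There is a constant $M$ such that $Ls\geq-M$ in $\C$.
\end{proposition}

\begin{proof}
Put $Y=-Ls$. We have
\begin{equation}\label{eq:Ls}
\tfrac12Lz=sLs+\Gamma(s).
\end{equation}
By Lemma \ref{lem:z}, it follows that $s|Y|\leq C_1$ in $\C$. We have to remove the factor $s$
from the upper bound.
\smallskip

\emph{A differential inequality for $Y$.} Applying $L$ to \eqref{eq:Ls}, we obtain
\[
\tfrac12L(Lz)=sL(Ls)+(Ls)^2+4\Gamma(s,Ls)+\mathcal R,\qquad
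\mathcal R:=L\Gamma(s)-2\Gamma(s,Ls).
\]
The third derivatives of $s$ cancel in $\mathcal R$, and
\[
\mathcal R=2\Tr\big((aD^2s)^2\big)+O\big(|\nabla s|\,|D^2s|+|\nabla s|^2\big)\geq-C ,
\]
since $\nabla s$ is bounded. By Lemma \ref{lem:bih}, $sLY+4\Gamma(s,Y)\geq Y^2-C_2$. After
multiplication by $s^3$, this becomes
\begin{equation}\label{eq:Y}
\dv(s^4a\nabla Y)+s^4\,\tilde b\cdot\nabla Y\geq s^3(Y^2-C_2)\qquad\text{in }\C .
\end{equation}

\emph{No boundary condition is needed.} For $M,\varepsilon>0$ let
\[
w=(Y-M)^+,\qquad\zeta=\min\{1,(s/\varepsilon-1)^+\}.
\]
The function $\zeta$ is Lipschitz and has compact support in $\C$. We multiply \eqref{eq:Y} by
$\zeta^2w$, integrate by parts and use Young's inequality:
\begin{align*}
\int_\C s^3(Y^2-C_2)\zeta^2w\,dx
&\leq\int_\C s^4\Big(-\zeta^2\Gamma(w)-2\zeta w\,\Gamma(w,\zeta)
+\zeta^2w\,\tilde b\cdot\nabla w\Big)dx\\
&\leq C_3\int_\C s^4w^2\big(|\nabla\zeta|^2+\zeta^2\big)\,dx .
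\end{align*}
The constants $C_1,C_2,C_3$ do not depend on $M$ or $\varepsilon$. We have $sw\leq C_1$, and
$Y^2\geq M^2$ wherever $w>0$. Fix $M$ with $M^2\geq C_2+C_1C_3+1$. Then
\[
\int_\C s^3\zeta^2w\,dx\leq C_1^2C_3\int_\C s^2|\nabla\zeta|^2dx
\leq C\,\big|\{\varepsilon<s<2\varepsilon\}\big| .
\]
The set $\C$ has finite measure, so the right-hand side tends to zero with $\varepsilon$. Hence
$w=0$, that is, $Y\leq M$.
\end{proof}

\section{Second adjoint}\label{sec:second}

Let $X$ be the uncontrolled state starting from $x\in\C$, let $\tau$ be its exit time from $\C$,
and let $y$ solve \eqref{eq:lin}. Before time $\tau$, the processes $P(X_t)$ and $Q^j(X_t)$ solve
a second adjoint equation of the type considered in \cite{OV}. We do not estimate that equation.
We only use the duality between $P(X_t)$ and $y_t$, in which $Q^j$ does not appear.

\begin{proposition}\label{prop:dual}
For all $x\in\C$ and $\eta\in\R^n$,
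\begin{gather}
\ip{P(x)\eta}{\eta}\geq\E\int_0^\tau e^{-rt}\ip{D^2f(X_t)y_t}{y_t}\,dt,\label{eq:dual1}\\
s(x)|\eta|^2\leq C\,\E\int_0^\tau e^{-rt}|y_t|^2dt .\label{eq:dual2}
\end{gather}
Consequently, there is $\kappa>0$ such that
\begin{equation}\label{eq:lower}
P\geq\kappa\,s\,I\qquad\text{in }\C .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal L$ be the generator of the pair $(X,y)$. For every $\theta\in\R$, the process
$X+\theta y$ solves the uncontrolled state equation. Hence
$\mathcal L[u(x+\theta y)]=(Lu)(x+\theta y)$ whenever $x+\theta y\in\C$. Differentiating twice at
$\theta=0$, we get
\[
(r-\mathcal L)\ip{P(x)y}{y}=\ip{D^2f(x)y}{y},\qquad x\in\C,\ y\in\R^n .
\]
Let $\tau_\varepsilon$ be the first time at which $s(X_t)\leq\varepsilon$. We apply It\^o's
formula on $[0,\tau_\varepsilon\wedge T]$ and drop the terminal term, which is nonnegative
because $u$ is convex. Letting $\varepsilon\to0$ and $T\to\infty$, we obtain \eqref{eq:dual1}. In
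particular, by (H2),
\begin{equation}\label{eq:fin}
\int_0^\infty e^{-rt}\,\E\big[|y_t|^2\chi_{\{\tau>t\}}\big]dt<\infty .
\end{equation}

Next, $s$ and $\nabla s$ are bounded, so Proposition \ref{prop:AB} gives
\begin{align*}
(r-\mathcal L)\big(s(x)|y|^2\big)
&=(rs-Ls)|y|^2-s\Big(2\ip{By}{y}+\sum_j|\Sigma_jy|^2\Big)
-2\sum_j(\sigma^j\cdot\nabla s)\ip{\Sigma_jy}{y}\\
&\leq C|y|^2 .
\end{align*}
By It\^o's formula on $[0,\tau_\varepsilon\wedge T]$, for $\varepsilon<s(x)$,
\[
s(x)|\eta|^2\leq C\,\E\int_0^\tau e^{-rt}|y_t|^2dt+\varepsilon\,\E\sup_{t\leq T}|y_t|^2
+Ce^{-rT}\,\E\big[|y_T|^2\chi_{\{\tau>T\}}\big].
\]
We first let $\varepsilon\to0$. Then we let $T\to\infty$ along a sequence on which the last term
tends to zero; such a sequence exists by \eqref{eq:fin}. This proves \eqref{eq:dual2}. Since
$D^2f\geq c_0I$, the two estimates imply \eqref{eq:lower}.
\end{proof}

We now translate \eqref{eq:lower} into geometry. Let $\delta(x)$ be the distance from $x\in\C$ to
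$\partial\C$, and let $s_0=(|H(0)|/2)^{1/2}$.

\begin{proposition}\label{prop:lip}
There is $c_1>0$ such that
\begin{equation}\label{eq:trans}
-\nu\cdot\nabla s\geq c_1\qquad\text{in }\{0<s\leq s_0\}.
\end{equation}
Near each $x_0\in\partial\C$, the set $\C$ is the subgraph of a Lipschitz function in the
direction $\nu(x_0)$. Moreover, $C^{-1}\delta\leq s\leq C\delta$ in $\C$, and
$\Psi(x,p,P)\geq C^{-1}$ at the points of $\C$ close to $\partial\C$.
\end{proposition}

\begin{proof}
Where $s\leq s_0$, inequality \eqref{eq:nup} gives $\nu\cdot p\geq|H(0)|/2$, so $|\nu|$ is
bounded away from zero. Since $\nabla s=-P\nu/(2s)$, it follows from \eqref{eq:lower} that
\[
-\nu\cdot\nabla s=\frac{\ip{P\nu}{\nu}}{2s}\geq\frac\kappa2|\nu|^2 .
\]
This proves \eqref{eq:trans}.

Fix $x_0\in\partial\C$. The field $\nu$ is continuous and $\nabla s$ is bounded. Hence there is a
ball centred at $x_0$ in which $-e\cdot\nabla s\geq c_1/2$ on $\C$, for all vectors $e$ in a
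neighbourhood of $\nu(x_0)$. As $s$ is continuous and vanishes outside $\C$, it is nonincreasing
in this ball along an open cone of directions. This gives the Lipschitz graph. Integrating
$\nabla s$ in the direction $\nu(x_0)$ up to $\partial\C$, we get $s\geq C^{-1}\delta$ near
$x_0$, and therefore in all of $\C$ by compactness. The bound $s\leq C\delta$ holds because $s$
is Lipschitz.

Finally, $\Psi(x,p,P)\geq2\Gamma(s)-2Ms$ by \eqref{eq:Ls} and Proposition \ref{prop:AB}. Near
$\partial\C$, the function $\Gamma(s)$ is bounded away from zero by \eqref{eq:trans}.
\end{proof}

\section{Regularity of the free boundary}\label{sec:fb}

The identity $z=-H(\nabla u)$ controls the derivatives of $u$ only in the direction $\nu$.
Because $\nu$ is transversal to $\partial\C$, this is enough to control all of them.

\begin{lemma}\label{lem:gain}
Let $k\geq0$ be an integer and let $0<\alpha<1$. If $u$ and $z$ belong to
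$C^{k+1,\alpha}(\Cb)$, then $u\in C^{k+2,\alpha}(\Cb)$.
\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

We shall use two known results on the obstacle problem. Both are local.

\begin{itemize}
\item[(F1)] (Caffarelli \cite{Ca}; in this form, Focardi, Gelli and Spadaro
\cite[Theorem 1.1]{FGS}.) Let $z\geq0$ solve $\dv(a\nabla z)=g\chi_{\{z>0\}}$, where $a$ is
Lipschitz, symmetric and uniformly elliptic, and $g$ is positive and H\"older continuous. At a
point $x_0\in\partial\{z>0\}$, either the limits of $\rho^{-2}z(x_0+\rho\,\cdot)$ as $\rho\to0$
are nonzero quadratic polynomials, or $\partial\{z>0\}$ is a $C^{1,\alpha}$ hypersurface near
$x_0$, for some $\alpha\in(0,1)$.\smallskip

\item[(F2)] (Kinderlehrer and Nirenberg \cite{KN}.) Let $\partial\C$ be of class $C^1$, and let
$z\in C^2(\Cb)$ satisfy $z=|\nabla z|=0$ on $\partial\C$ and $Lz=g$ in $\C$, where $L$ is
elliptic with smooth coefficients. If $g$ does not vanish on $\partial\C$ and is of class
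$C^{k,\alpha}$ in a neighbourhood of it, with $k\geq1$, then $\partial\C$ is of class
$C^{k+1,\alpha}$.
\end{itemize}

\begin{proposition}\label{prop:smooth}
The boundary $\partial\C$ is of class $C^\infty$, and $u\in C^\infty(\Cb)$. If $\mathbf n$ is the
outer unit normal, then $\nu\cdot\mathbf n>0$ on $\partial\C$.
\end{proposition}

\begin{proof}
Since $\C$ has a Lipschitz boundary, functions in $C^{k,\alpha}(\Cb)$ extend to $\R^n$ with the
same regularity. We use such extensions without further mention.

By Lemma \ref{lem:z}, both $u$ and $z$ belong to $C^{1,\alpha}(\Cb)$ for every $\alpha<1$. Lemma
\ref{lem:gain} with $k=0$ gives $u\in C^{2,\alpha}(\Cb)$ for every $\alpha<1$. By
\eqref{eq:obst},
\[
\dv(a\nabla z)=g\chi_\C,\qquad g:=\Psi(x,p,P)-\tilde b\cdot\nabla z .
\]
The function $g$ is H\"older continuous on $\Cb$. It is positive on $\partial\C$ by Proposition
\ref{prop:lip}, since $\nabla z=0$ there. By the same proposition, $z$ vanishes near each
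$x_0\in\partial\C$ on an open cone with vertex $x_0$. This excludes the first alternative in
(F1). By compactness, $\partial\C\in C^{1,\alpha}$ for some $\alpha\in(0,1)$, which we now fix.

Suppose that $\partial\C\in C^{k,\alpha}$ and $u\in C^{k+1,\alpha}(\Cb)$ for some $k\geq1$. Then
$\nabla z$ and $g$ belong to $C^{k-1,\alpha}(\Cb)$. Each derivative $\partial_iz$ belongs to
$H^1_0(\C)$ and solves
\[
\dv(a\nabla\partial_iz)=\dv\big(ge_i-\partial_ia\,\nabla z\big)\qquad\text{in }\C .
\]
By Schauder theory (\cite[Theorem 8.34]{GT} for $k=1$, and \cite[Theorem 6.19]{GT} for
$k\geq2$), we have $\partial_iz\in C^{k,\alpha}(\Cb)$. Lemma \ref{lem:gain} now gives
$u\in C^{k+2,\alpha}(\Cb)$. Hence $Lz=\Psi(x,p,P)\in C^{k,\alpha}(\Cb)$, and (F2) gives
$\partial\C\in C^{k+1,\alpha}$. This completes the induction.

The inequality $\nu\cdot\mathbf n>0$ holds because $\C$ is locally a Lipschitz subgraph in the
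direction $\nu$.
\end{proof}

It remains to describe $u$ outside $\C$. For $\bar x\in\partial\C$, we denote by $P(\bar x)$ the
limit of $P$ from inside. Since $\nabla z$ vanishes on $\partial\C$,
\begin{equation}\label{eq:Pnu}
P(\bar x)\nu(\bar x)=0 .
\end{equation}

\begin{proposition}\label{prop:ext}
The map $F(\bar x,t)=\bar x+t\nu(\bar x)$ is a diffeomorphism from $\partial\C\times[0,\infty)$
onto $\R^n\setminus\C$. On this set $\nabla u(F(\bar x,t))=p(\bar x)$, and
\begin{equation}\label{eq:ray}
D^2u(F(\bar x,t))=P(\bar x)\big(I+t\,D^2H(p(\bar x))P(\bar x)\big)^{-1}\leq P(\bar x).
\end{equation}
In particular, $u$ is smooth on $\R^n\setminus\C$ up to the boundary, and
$u\in C^{2,1}_{\rm loc}(\R^n)$.
\end{proposition}

\begin{proof}
Let $x\notin\C$, so that $p(x)\in\partial K$. By convexity of $u$, the function
$t\mapsto\nu(x)\cdot p(x+t\nu(x))$ is nondecreasing. On the other hand, $p(x)$ is the only
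maximizer of $q\mapsto\nu(x)\cdot q$ over $K$. Hence
\begin{equation}\label{eq:const}
p(x+t\nu(x))=p(x),\qquad t\geq0 .
\end{equation}
Thus the ray stays outside $\C$, and it is an integral curve of the Lipschitz field $\nu$.

Let us follow the integral curve through $x$ backwards. As long as it stays outside $\C$, it is a
segment on which $p$ is constant, by \eqref{eq:const} and uniqueness of integral curves. Along
it, $u$ decreases at the rate $\nu\cdot p\geq|H(0)|$. Since $u$ is bounded from below, the curve
reaches $\partial\C$. So $F$ is onto.

If two pairs have the same image, then by \eqref{eq:const} their base points have the same value
of $\nu$, and one of them lies on the ray issued from the other. A ray cannot meet $\partial\C$
at a positive time, because by transversality it would lie in $\C$ just before. So $F$ is one to
one.

Put $A=I+t\,D^2H(p(\bar x))P(\bar x)$. The product of a positive definite and a positive
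semidefinite matrix has nonnegative eigenvalues, so $A$ is invertible. By \eqref{eq:Pnu}, the
differential of $F$ maps $(e,\theta)\in T_{\bar x}\partial\C\times\R$ to
$A(e+\theta\nu(\bar x))$. It is invertible because $\nu$ is transversal. Hence $F$ is a
diffeomorphism.

Differentiating $\nabla u(F(\bar x,t))=p(\bar x)$ and using \eqref{eq:Pnu} again, we get
$D^2u(F)A=P(\bar x)$. This is the identity in \eqref{eq:ray}. The inequality follows from
\[
PA^{-1}=P^{1/2}\big(I+tP^{1/2}D^2H\,P^{1/2}\big)^{-1}P^{1/2}.
\]
At $t=0$, \eqref{eq:ray} shows that the inner and the outer limit of $D^2u$ agree. Since $D^2u$
is smooth on each side, it is locally Lipschitz on $\R^n$.
\end{proof}

\section{Principle of smooth fit}\label{sec:main}

For $x=F(\bar x,t)\notin\C$ we set $\pi(x)=\bar x$, and for $x\in\C$ we set $\pi(x)=x$. The
\emph{reflected diffusion} starting from $\pi(x)$ is the pair of continuous adapted processes
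$(\bar X,\Lambda)$ such that
\begin{equation}\label{eq:refl}
d\bar X_t=b(\bar X_t)\,dt+\sigma(\bar X_t)\,dW_t-\nu(\bar X_t)\,d\Lambda_t,\qquad
\bar X_0=\pi(x),\qquad\bar X_t\in\Cb ,
\end{equation}
where $\Lambda_0=0$, and $\Lambda$ is nondecreasing and increases only when
$\bar X\in\partial\C$. In a smooth bounded open set, with Lipschitz coefficients and a smooth
field such that $\nu\cdot\mathbf n>0$, this equation has a unique strong solution \cite{LS,DI}.
By Proposition \ref{prop:smooth}, this result applies here.

\begin{theorem}\label{thm:main}
Let $n\geq1$ and assume (H1)--(H4). Let $V$ be the value function of
\eqref{eq:state}--\eqref{eq:cost}, and put $\C=\{H(\nabla V)<0\}$ and $\nu=DH(\nabla V)$.
\begin{itemize}
\item[(a)] $V$ belongs to $C^{2,1}_{\rm loc}(\R^n)$ and is a classical solution of
\eqref{eq:HJB}. Its restrictions to $\Cb$ and to $\R^n\setminus\C$ are of class $C^\infty$. It is
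not of class $C^3$ near any point of $\partial\C$.
\item[(b)] $\C$ is a nonempty bounded open set with $C^\infty$ boundary, and
$\nu\cdot\mathbf n>0$ on $\partial\C$. For some $\kappa>0$, we have
$D^2V\geq\kappa\sqrt{-H(\nabla V)}\,I$.
\item[(c)] For every $x\in\R^n$, the unique optimal control is
\begin{equation}\label{eq:opt}
\bar\xi_t=x-\pi(x)+\int_0^t\nu(\bar X_\theta)\,d\Lambda_\theta ,
\end{equation}
where $(\bar X,\Lambda)$ solves \eqref{eq:refl}.
\end{itemize}
\end{theorem}

\begin{proof}
Let $u$ be the convex solution of Theorem \ref{thm:exist}. Propositions \ref{prop:dual},
\ref{prop:smooth} and \ref{prop:ext} give (a) and (b) for $u$, except for the last claim in (a).
That claim holds because $Lz$ jumps across $\partial\C$, from a positive value to zero, by
\eqref{eq:obst} and Proposition \ref{prop:lip}. It remains to prove that $u=V$, together with
(c).

Let $\xi$ be a control with finite cost. By (H2), $\E\int_0^\infty e^{-rt}|X_t|^2dt<\infty$. Since
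$\nabla u\in K$, we have $\nabla u\cdot\gamma\leq\ell(\gamma)$ and
$u(x')-u(x'-\gamma)\leq\ell(\gamma)$ for all $x',\gamma\in\R^n$. Moreover, $ru-Lu\leq f$
everywhere. It\^o's formula for $u\in C^2$ therefore gives
\begin{equation}\label{eq:verif}
u(x)\leq\E\Big[\int_0^Te^{-rt}f(X_t)\,dt+\int_{[0,T]}e^{-rt}\ell(d\xi_t)+e^{-rT}u(X_T)\Big].
\end{equation}
As $u$ is Lipschitz, $e^{-rT}\E|u(X_T)|\to0$ along a sequence $T\to\infty$. Hence
$u(x)\leq J(x,\xi)$.

For the control \eqref{eq:opt}, equality holds in \eqref{eq:verif}. Indeed,
$u(x)-u(\pi(x))=\ell(x-\pi(x))$ by \eqref{eq:const}. Furthermore, $ru-Lu=f$ on $\Cb$, and
$\nabla u\cdot\nu=\ell(\nu)$ on $\partial\C$. Since $\bar X$ is bounded, letting $T\to\infty$
gives $u(x)=J(x,\bar\xi)$. So $u=V$, and $\bar\xi$ is optimal.

The average of two optimal controls produces the average of their states, and the cost of the
control is convex. Since $f$ is strictly convex, the two states agree $\mP\otimes dt$-a.e. By
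right continuity they are indistinguishable, and by \eqref{eq:state} so are the controls.
\end{proof}

The discount plays no role in Sections \ref{sec:first}--\ref{sec:fb}. We can therefore also treat
the ergodic cost
\[
J_0(x,\xi)=\limsup_{T\to\infty}\frac1T\,\E\Big[\int_0^Tf(X_t)\,dt+\int_{[0,T]}\ell(d\xi_t)\Big].
\]

\begin{theorem}\label{thm:erg}
Assume (H1)--(H3), and assume that the inequality in (H4) holds with $c=0$. Then there exist
$\lambda\in\R$ and a convex function $u\in C^{2,1}_{\rm loc}(\R^n)$ such that
\[
\max\big\{\lambda-Lu-f,\ H(\nabla u)\big\}=0\qquad\text{in }\R^n .
\]
The function $u$ has the regularity described in (a) of Theorem \ref{thm:main}, and it satisfies
(b). Moreover, $\lambda=\min_\xi J_0(x,\xi)$ for every $x$, and the minimum is attained by the
control \eqref{eq:opt} associated with $u$.
\end{theorem}

\begin{proof}
See the Appendix.
\end{proof}

\section{Appendix}

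\subsection{Proof of Lemma \ref{lem:gain}}

Put $\theta=\max\{1,k+\alpha\}$. The constants below depend on the order of the derivatives
involved.
\smallskip

\textbf{(i)} We first claim that
\begin{equation}\label{eq:int1}
|D^jp|\leq C\delta^{-(j-\theta)^+}\qquad\text{in }\C,\quad j\geq1 .
\end{equation}
Fix $x\in\C$, write $\delta=\delta(x)$, and let $T_u$ be the Taylor polynomial of $u$ at $x$ of
degree $k+1$. On $B_{\delta/2}(x)$ we have $|u-T_u|\leq C\delta^{1+\theta}$. For $k=0$ this uses
the fact that $\nabla u$ is Lipschitz. The function
\[
(L-r)(u-T_u)=-f-(L-r)T_u
\]
has bounded derivatives of every order, and those of order less than $k$ vanish at $x$. Its
derivatives of order $j$ are therefore $O(\delta^{k-j})$ on the ball. Since $k\geq\theta-1$, the
scaled interior Schauder estimates give \eqref{eq:int1} for $j\geq k+1$. For $j\leq k$, the
derivative $D^jp$ is bounded by assumption.
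\smallskip

\textbf{(ii)} Next we show that
\begin{equation}\label{eq:int2}
|D^{k+3}z|\leq C\delta^{\alpha-2}\qquad\text{in }\C .
\end{equation}
By \eqref{eq:int1} and the chain rule, the derivatives of order $j$ of $\Psi(x,p,P)$ are
$O(\delta^{-(j+1-\theta)^+})$. Let $T_z$ be the Taylor polynomial of $z$ at $x$ of degree $k+1$,
and put
\[
R=L(z-T_z)=\Psi(\cdot,p,P)-LT_z .
\]
On $B_{\delta/2}(x)$ we then have
\[
|z-T_z|\leq C\delta^{k+1+\alpha},\qquad|D^jR|\leq C\delta^{k-1+\alpha-j}\quad(j\geq k).
\]
The derivatives of $R$ of order less than $k$ vanish at $x$. By integration, the bound on $D^jR$
therefore holds for $j<k$ as well. The scaled interior Schauder estimates for $z-T_z$ give
\eqref{eq:int2}.
\smallskip

\textbf{(iii)} We differentiate $z=-H(p)$ exactly $k+3$ times. The leading term is
$-(\nu\cdot\nabla)D^{k+3}u$. Every other term is a bounded multiple of a product
$D^{j_1}p\cdots D^{j_m}p$, with $m\geq2$, $j_i\geq1$ and $j_1+\dots+j_m=k+3$. Since $\theta\geq1$
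and $m\geq2$,
\[
\sum_{i=1}^m(j_i-\theta)^+\leq k+2-\theta\leq2-\alpha .
\]
By \eqref{eq:int1}, \eqref{eq:int2} and Proposition \ref{prop:lip}, it follows that
\[
\big|(\nu\cdot\nabla)D^{k+3}u\big|\leq Cs^{\alpha-2}\qquad\text{in }\C .
\]
Let $0<s(x)<s_0$, and follow the integral curve of $-\nu$ that starts from $x$. By
\eqref{eq:trans}, $s$ increases along it with speed at least $c_1$, until it reaches the value
$s_0$. The set $\{s\geq s_0\}$ is a compact subset of $\C$, so $D^{k+3}u$ is bounded on it. Hence
\[
|D^{k+3}u(x)|\leq C+C\int_{s(x)}^{s_0}\rho^{\alpha-2}d\rho\leq C\delta(x)^{\alpha-1}.
\]
In a bounded open set with Lipschitz boundary, a function whose gradient is
$O(\delta^{\alpha-1})$ is $\alpha$-H\"older continuous up to the boundary. Thus
$D^{k+2}u\in C^{0,\alpha}(\Cb)$. \qed

\subsection{Proof of Theorem \ref{thm:erg}}

We may assume that $f\geq0$. For $0<r\leq1$, let $V_r$, $\C_r$ and $z_r$ be the objects given by
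Theorem \ref{thm:main}. In this proof the constants do not depend on $r$.

Since $c=0$, the feedback $d\xi_t=X_t\,dt$ keeps $\E|X_t|^2$ bounded in time. Hence
$0\leq rV_r(0)\leq C$. The functions $V_r$ are uniformly Lipschitz, because $\nabla V_r\in K$. In
$\C_r$ we have
\[
0\leq\Tr(aD^2V_r)=rV_r-b\cdot\nabla V_r-f\leq C(1+|x|)-f .
\]
By (H2), the sets $\C_r$ lie in a fixed ball, and $D^2V_r\leq CI$ in $\C_r$. By \eqref{eq:ray},
this bound holds on all of $\R^n$. It then follows from \eqref{eq:obst} that $|Lz_r|\leq C$.
Finally, $V_r$ increases along the rays of Proposition \ref{prop:ext}. Its minimum is therefore
attained in $\overline{\C_r}$, and $V_r-V_r(0)\geq-C$.

Along a sequence $r\to0$, we have $rV_r(0)\to\lambda$, and $V_r-V_r(0)\to u$ in $C^1_{\rm loc}$.
Then $rV_r\to\lambda$ locally uniformly, and every compact subset of $\{H(\nabla u)<0\}$ is
eventually contained in $\C_r$. Hence $u$ is a convex solution in the sense of Definition
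\ref{def}, with $r=0$ and with $f-\lambda$ in place of $f$. Sections
\ref{sec:first}--\ref{sec:fb} apply to it and give the stated regularity.

If $J_0(x,\xi)<\infty$, then $T^{-1}\int_0^T\E|X_t|^2dt$ is bounded for large $T$. So $\E|X_T|$
is bounded along a sequence $T\to\infty$. Inequality \eqref{eq:verif}, with $r=0$ and $f-\lambda$
in place of $f$, then gives $J_0(x,\xi)\geq\lambda$. For the control \eqref{eq:opt}, equality
holds in \eqref{eq:verif} and the state is bounded. Hence $J_0(x,\bar\xi)=\lambda$. \qed

\end{document}
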